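\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{claimproof}{\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\diamond$}}{\end{proof}}

\newcommand{\pls}{\textup{\textsf{PLS}}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\R}{\mathcal{R}}

\title{$k$-Opt Local Search for the Traveling Salesman Problem\\ Is Tightly PLS-Complete for Every $k\ge 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A traveling salesman tour is $k$-optimal if it cannot be shortened by exchanging at most $k$ of its edges.
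Heimann, Hoang, and Hougardy proved that finding such a tour is complete for the class \pls{} (polynomial time local search) when $k\ge 15$.
We prove this for every $k\ge 2$, which is the whole range and includes the classical 2-Opt and 3-Opt heuristics.
Moreover, the problem is complete under tight reductions for each of these values of $k$.
Both statements also hold for metric instances.
\end{abstract}

\section{Introduction}

In the Traveling Salesman Problem (TSP) we are given a complete graph with edge weights and look for a Hamiltonian cycle of minimum weight.
The $k$-Opt algorithm improves a tour by exchanging at most $k$ edges at a time, and it stops when no such exchange helps.
We write TSP/$k$-Opt for the problem of computing, by any method, a tour at which this algorithm stops.

Johnson, Papadimitriou, and Yannakakis~\cite{JPY88} introduced the class \pls{} to study problems of this kind.
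If a local optimum of one \pls-complete problem can be found in polynomial time, then the same is true for every problem in \pls.
Sch\"affer and Yannakakis~\cite{SY91} added the notion of a tight reduction, which also preserves the lengths of improving sequences from below.
A tightly \pls-complete problem has the \emph{all-exp property}: on some instances and initial solutions, local search takes exponentially many steps under every pivot rule.

Krentel~\cite{Kre89} gave a \pls-completeness proof for TSP/$k$-Opt with a very large constant $k$, and Papadimitriou~\cite{Pap92} gave one for a variant of the Lin--Kernighan heuristic.
The complexity for small $k$ was posed as an open problem by Monien, Dumrauf, and Tscheuschner~\cite{MDT10}, and for $k=2$ by Englert, R\"oglin, and V\"ocking~\cite{ERV14}.
Heimann, Hoang, and Hougardy pointed out that Krentel's proof does not treat local optima containing edges of prohibitive weight.
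They gave a complete proof for $k\ge 17$~\cite{HHH24} and then for $k\ge 15$~\cite{HHH26b}, which to our knowledge is the best bound so far.
Their paper ends with two questions: whether TSP/$k$-Opt is \pls-complete for $k<15$, and whether it is tightly \pls-complete for some constant $k$.

More is known about the behavior of the algorithm from a given initial tour.
The same authors established the all-exp property for $k\ge5$~\cite{HHH24}, for $k\ge3$~\cite{HHH26a}, and recently for $k=2$~\cite{HHH26c}.
Fischer and Torenvliet~\cite{FT95} showed that it is \textsf{PSPACE}-hard to compute a 2-optimal tour that is reachable from a given tour.
These results leave open whether some other algorithm finds a 2-optimal or 3-optimal tour in polynomial time.

We answer both questions of~\cite{HHH26b}, for all values of $k$.

\begin{theorem}\label{thm:main}
For every fixed $k\ge 2$, TSP/$k$-Opt is tightly \pls-complete. This remains true for instances that satisfy the triangle inequality.
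\end{theorem}

The range of $k$ cannot be extended, since exchanging a single edge never yields a different tour.
By~\cite{SY91}, the theorem also gives another proof of the all-exp property for all $k\ge2$.

We reduce from a version of Maximum Constraint Assignment that Dumrauf and Monien~\cite{DM13} proved to be tightly \pls-complete.
In Section~\ref{sec:reduction} we first rewrite it as a system in which \emph{agents} are grouped into \emph{blocks}, and two blocks can \emph{react} to form blocks of larger weight.
Each agent then becomes a gadget that stores one symbol from a large alphabet, and each block becomes a subpath of the tour.
Two such subpaths react by joining at their ends, after which a fixed sequence of improving 2-swaps rewrites the joint path in the manner of a Turing machine.
Because this sequence acts within one subpath, its validity does not depend on the order and orientation of the rest of the tour.

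The main task is to understand \emph{all} 2-optimal tours.
In Section~\ref{sec:tidy} we show that they traverse every gadget in the intended way.
In Section~\ref{sec:nonedges} we show that they consist of whole blocks, no two of which can react; the weights are chosen so that a damaged block can be taken apart by improving 2-swaps.
This already gives \pls-completeness for every $k\ge2$.
Section~\ref{sec:standard} contains the additional arguments for tightness, and Section~\ref{sec:complete} proves Theorem~\ref{thm:main}.

\paragraph{Ideas taken from earlier work.}
From~\cite{HHH24,HHH26b} we take the plan of completing a graph by \emph{non-edges} whose weights grow exponentially with a priority of their endpoints, and of padding the construction according to $k$.
Simulating one flip by a sequence of small improving moves is a familiar device; see~\cite{HHH26a} for the TSP and~\cite{KM22} for independent sets.
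Our gadgets and our treatment of non-edges are different from those of~\cite{HHH26b}, where non-edges are removed by 3-swaps.

\section{Preliminaries}

\subsection{Local search problems and tight reductions}

An instance of a local search problem has a finite set of solutions of polynomial size, an integer objective function, and a set of neighbors for each solution.
Its \emph{transition graph} has an arc from each solution to each strictly better neighbor.
The sinks of this graph are the \emph{local optima}.
The problem is in \pls{} if in polynomial time one can compute some solution, evaluate the objective, and find a better neighbor of a solution or report that there is none.

\begin{definition}[\cite{JPY88,SY91}]\label{def:tight}
A \emph{\pls-reduction} consists of polynomial-time maps $h$ and $g$, where $h$ sends an instance $I$ of the first problem to an instance $h(I)$ of the second, and $g$ sends solutions of $h(I)$ to solutions of $I$ and local optima to local optima.
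It is \emph{tight} if for every $I$ there is a set $\R$ of solutions of $h(I)$ with the following properties.
\begin{enumerate}[(T1)]
\item Every local optimum of $h(I)$ is in $\R$.
\item Given a solution of $I$, one can compute in polynomial time a preimage under $g$ that lies in $\R$.
\item If a path in the transition graph of $h(I)$ leads from $\tau\in\R$ to $\tau'\in\R$ and has no inner vertex in $\R$, then $g(\tau)=g(\tau')$ or $(g(\tau),g(\tau'))$ is an arc of the transition graph of $I$.
\end{enumerate}
\end{definition}

A problem in \pls{} is \emph{(tightly) \pls-complete} if every problem in \pls{} has a (tight) \pls-reduction to it.
Tight reductions compose.

\subsection{TSP/\texorpdfstring{$k$}{k}-Opt}

A \emph{tour} is a Hamiltonian cycle.
A \emph{$k$-swap} turns a tour into another tour by replacing at most $k$ edges, and its \emph{gain} is the decrease in weight.
It is \emph{improving} if the gain is positive.
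A tour without an improving $k$-swap is \emph{$k$-optimal}.
For fixed $k$, TSP/$k$-Opt is in \pls.
For $k\ge2$, every $k$-optimal tour is 2-optimal.

Orient a tour and let $x^+$ be the successor of a vertex $x$.
If the edges $xx^+$ and $zz^+$ are vertex-disjoint, then replacing them by $xz$ and $x^+z^+$ is a 2-swap.
We call this \emph{recombining} the two edges.
It reverses the subpath between them.

Adding the same constant to all edge weights does not change any gain.
A large constant makes the weights positive and enforces the triangle inequality~\cite{Kre89}.
We are therefore free to use arbitrary integer weights.

\subsection{Maximum Constraint Assignment}

An instance of $(6,2,2)$-MCA consists of Boolean variables and constraints.
A constraint involves at most six variables and is a table that gives an integer weight for each assignment of them.
Each variable occurs in at most two constraints.
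The objective $f(\sigma)$, to be maximized, is the sum of the weights that the constraints give to the assignment $\sigma$.
The neighbors of $\sigma$ are obtained by \emph{flipping} one variable.

\begin{theorem}[Dumrauf and Monien~\cite{DM13}]\label{thm:DM}
$(6,2,2)$-MCA with the flip neighborhood is tightly \pls-complete.
\end{theorem}

\section{The main reduction}\label{sec:reduction}

Fix $k\ge2$ and an instance $I$ of $(6,2,2)$-MCA.
By adding constants to the tables and adding all-zero constraints, we may assume that all table entries are nonnegative and that every variable occurs in exactly two constraints.
We add one more constraint $Z$, which has no variables and weight zero.
It will serve as a lock in the proof of tightness.
Let $n$ be the number of constraints, and let $\Phi$ be the sum of their largest table entries.

For each variable, match its two values with its two constraints.
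An assignment then selects one of the two constraints, and we say that this constraint \emph{holds} the variable.
The set $S$ of variables held by a constraint $C$ determines the values of all variables of $C$, and hence the weight of $C$, which we denote by $F_C(S)$.
A flip hands one variable from one of its constraints to the other.

\subsection{Blocks and reactions}\label{sec:blocks}

The set $\X$ of \emph{agents} consists of the variables and, for each constraint $C$, of an agent $R_C$ and $k+1$ \emph{private agents} $X_C^1,\dots,X_C^{k+1}$.
Note that $|\X|\ge3$.
A \emph{block} is a named sequence of distinct agents, and its first agent is its \emph{root}.
Blocks with different names are regarded as different even if their sequences agree.
There are four types of blocks.
\begin{enumerate}[(a)]
\item For each agent $X$, the \emph{singleton} $(X)$.
\item For each constraint $C$ and $1\le j\le k$, the block $(R_C,X_C^1,\dots,X_C^j)$.
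\item For each constraint $C$ and each possibly empty sequence $S$ of distinct variables of $C$, the block $[C,S]:=(R_C,X_C^1,\dots,X_C^{k+1},S)$.
\item Three blocks $M^1_\mu,M^2_\mu,M^3_\mu$ for each transfer $\mu$, as defined next.
\end{enumerate}
A \emph{transfer} $\mu$ consists of two disjoint blocks $[C,S]$ and $[D,T]$ and a variable $\xi$ of $C$ that occurs in $T$, such that
\[
F_C(S+\xi)+F_D(T-\xi)>F_C(S)+F_D(T).
\]
Here $S+\xi$ is $S$ with $\xi$ appended, and $T-\xi$ is $T$ with $\xi$ deleted.
The blocks $M^1_\mu$ and $M^3_\mu$ consist of all agents of $[C,S]$ and $[D,T]$ except $R_D$.
The block $M^2_\mu$ contains, in addition, the private agents of $Z$.
All three have root $R_C$, and the other agents are ordered arbitrarily.

A \emph{reaction} replaces two disjoint blocks, its \emph{reactants}, by one or two \emph{products} on the same agents.
For each block $P'$ of type (b) or (c) there is an \emph{absorption} $P+(X)\to P'$, where $X$ is the last agent of $P'$ and $P$ is the block of type (a), (b), or (c) obtained by deleting it.
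For each transfer $\mu$ there are four \emph{rearrangements}:
\begin{align*}
[C,S]+[D,T]&\to M^1_\mu+(R_D) &&\text{(merge)},\\
M^1_\mu+[Z,\emptyset]&\to M^2_\mu+(R_Z) &&\text{(commit)},\\
M^2_\mu+(R_Z)&\to M^3_\mu+[Z,\emptyset] &&\text{(release)},\\
M^3_\mu+(R_D)&\to [C,S+\xi]+[D,T-\xi] &&\text{(split)}.
\end{align*}
In each rearrangement $P+Q\to P'+Q'$, the block $P'$ has the same root as $P$, and $Q'$ has the same root as $Q$.

A block of type (c) or (d) \emph{records} a set of variables for each constraint whose private agents it contains.
The block $[C,S]$ records $S$ for $C$.
The block $M^1_\mu$ records $S$ for $C$ and $T$ for $D$.
The blocks $M^2_\mu$ and $M^3_\mu$ record $S+\xi$ for $C$ and $T-\xi$ for $D$, and $M^2_\mu$ records $\emptyset$ for $Z$.
Among the rearrangements, only a commit changes the recorded sets.

Let $F(P)$ be the sum of the constraint weights of the sets recorded by $P$, with $F(P)=0$ for types (a) and (b).
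Let $\eta(M^1_\mu)=1$, $\eta(M^2_\mu)=-2$, $\eta(M^3_\mu)=-1$, and $\eta(P)=0$ for all other blocks.
With $\theta:=4n$ and $\kappa:=\theta(\Phi+1)$, the \emph{weight} of a block is
\[
w(P):=\kappa\,(|P|-1)+\theta F(P)+\eta(P).
\]
Singletons have weight zero.
Every reaction increases the total weight: an absorption by at least $\kappa-\theta\Phi$, a commit by at least $\theta-3$, and the others by $1$.

A \emph{partition} is a set $\pi$ of blocks that covers every agent exactly once, and $w(\pi)$ is its total weight.
It is \emph{stable} if it does not contain both reactants of any reaction.
It is \emph{complete} if all its singletons are of the form $(R_C)$.
A complete partition has no block of type (b), because the next private agent would be a singleton.
Hence it records one set for each constraint, and these sets partition the variables.
They define an assignment $\sigma(\pi)$.

\begin{lemma}\label{lem:partition}
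\begin{enumerate}[(a)]
\item If $\pi$ is stable, then it is complete and $\sigma(\pi)$ is a local optimum of $I$.
\item If $\pi$ is complete and $w(\pi')\ge w(\pi)$, then $\pi'$ is complete and $f(\sigma(\pi'))\ge f(\sigma(\pi))$.
\end{enumerate}
\end{lemma}

\begin{proof}
An agent $R_C$ occurs only as a root, and every non-singleton block with this root contains $X_C^1$.

(a) If $M^2_\mu\in\pi$, then $(R_Z)\in\pi$, and a release applies.
If $M^3_\mu\in\pi$, then $(R_D)\in\pi$, and a split applies.
So $\pi$ contains no such blocks.

Let $C$ be a constraint such that $X_C^1$ does not lie in a block $M^1_\mu$ of $\pi$.
If the block of $R_C$ were $(R_C,X_C^1,\dots,X_C^j)$ with $0\le j\le k$, then $X_C^{j+1}$ would be a singleton and could be absorbed.
Hence the block of $R_C$ has type (c).
For $C=Z$ this gives $[Z,\emptyset]\in\pi$.
So $\pi$ contains no block $M^1_\mu$, as otherwise a commit applies.
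Thus every constraint has a block of type (c) in $\pi$.
No variable is a singleton, since either of its constraints could absorb it.
Therefore $\pi$ is complete.
An improving flip of $\sigma(\pi)$ would define a transfer whose merge applies to $\pi$.

(b) Every partition has at least $n$ blocks, with equality exactly if it is complete.
Its weight is
\[
w(\pi)=\kappa\,(|\X|-|\pi|)+\theta\sum_{P\in\pi}F(P)+\sum_{P\in\pi}\eta(P).
\]
The first sum lies in $[0,\Phi]$, and it equals $f(\sigma(\pi))$ if $\pi$ is complete.
The second sum lies in $[-2n,n]$.
The statement follows from $\theta>3n$ and $\kappa>\theta\Phi+3n$.
\end{proof}

\subsection{Agent gadgets}\label{sec:gadgets}

Every agent will own a set of at least two \emph{symbols}, specified in Section~\ref{sec:scripts}.
Suppose that it owns $q$ symbols, and identify them with the integers modulo $q$ in any order.
The \emph{gadget} of the agent has two vertices $a_s$ and $b_s$ for each symbol $s$.
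The edges $a_sb_{s+1}$ are its \emph{fixed edges}, and the edges $a_sb_s$ are its \emph{default edges}.
Together they form a cycle through the gadget.
An edge $a_sa_{s'}$ within a gadget is a \emph{chord}.
An edge $b_sa_{s'}$ within a gadget that is neither fixed nor default is a \emph{jump}.

The vertex set $V$ of the TSP instance is the disjoint union of all gadgets.
An edge between two different gadgets is a \emph{link}.

A gadget has two kinds of \emph{states}, both of which are spanning paths.
\begin{itemize}
\item The \emph{pure state} $s$ is the cycle without $a_sb_s$. Its ends are $a_s$ and $b_s$.
\item For $s\ne s'$, the \emph{mixed state} $\{s,s'\}$ is the cycle without $a_sb_s$ and $a_{s'}b_{s'}$, together with the chord $a_sa_{s'}$. Its ends are $b_s$ and $b_{s'}$.
\end{itemize}
The ends of a state are its \emph{hands}, and a symbol $s$ is \emph{present} if $b_s$ is a hand.
A \emph{chain} is a path formed by states of distinct gadgets and links between their hands.
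A tour is \emph{tidy} if it traverses every gadget in one piece and in one of its states.

The following 2-swaps turn a tidy tour into a tidy tour.
\begin{itemize}
\item \emph{Opening $s'$ at $a_s$.}
The gadget is in the pure state $s\ne s'$, and $a_sz$ is the link at $a_s$.
Replace $a_sz$ and $a_{s'}b_{s'}$ by $b_{s'}z$ and $a_sa_{s'}$.
The new state is $\{s,s'\}$.
\item \emph{Closing $s$.}
The gadget is in the mixed state $\{s,s'\}$, and $b_sz$ is the link at $b_s$.
Replace $b_sz$ and $a_sa_{s'}$ by $a_{s'}z$ and $a_sb_s$.
The new state is the pure state $s'$.
\item \emph{Recombining two links.}
This reverses a sequence of gadgets and keeps their states.
\end{itemize}
We also apply these operations to chains.
If the hand concerned is an end of the chain, then there is no link to replace, and the chain just gets a new end.

\subsection{Symbols and scripts}\label{sec:scripts}

Each agent $X$ owns a \emph{root symbol} $r_X$.
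For each block $P=(X_0,\dots,X_m)$ we put $P_0:=r_{X_0}$, and for $1\le i\le m$ we give $X_i$ a new symbol $P_i$.
We call $P_0,\dots,P_m$ the \emph{block symbols} of $P$, and $t_P:=P_m$ its \emph{top symbol}.
In particular, $r_X$ is the top symbol of $(X)$, and each top symbol is the top symbol of only one block.
The agent $X_m$ also gets a new \emph{display symbol} $d_P$.
The chord $a_{t_P}a_{d_P}$ is a \emph{cap chord}.
All remaining symbols are \emph{script symbols}, which we introduce below.

A \emph{stack} is a chain of pure states $s_0,\dots,s_m$, where $s_0$ is a root symbol, joined by the links $b_{s_i}a_{s_{i-1}}$.
We say that $s_i$ \emph{rests on} $s_{i-1}$ and that $s_m$ is \emph{uppermost}.
The stack $P_0,\dots,P_m$ is the \emph{bare chain} of the block $P$.
Opening $d_P$ at its end $a_{t_P}$ gives the \emph{capped chain} of $P$, whose ends are the \emph{root end} $b_{P_0}$ and the \emph{display end} $b_{d_P}$.

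Consider a left and a right stack whose uppermost symbols $s$ and $s^*$ are joined by the link $a_sa_{s^*}$.
We call this link the \emph{head}.
We write the chain from the left root to the right root and mark the head by a bar.
To \emph{pass} the agent of $s$ with a new symbol $s'$ means to open $s'$ at $a_s$ and then to close $s$.
If $s$ rested on $y$, then the effect is
\[
\cdots\, y\; s \mid s^*\cdots\quad\longrightarrow\quad \cdots\, y \mid s'\; s^*\cdots,
\]
and symmetrically for the right stack.
So a pass moves the head across one agent and keeps the order of the agents.
The head is at the \emph{left end} if the left stack consists only of its root, and similarly for the \emph{right end}.

To change the order we use an \emph{exchange}.
If the chain is $\cdots y\;u\mid v\;y'\cdots$, the exchange recombines the links $b_ua_y$ and $b_va_{y'}$.
This gives the links $b_va_y$ and $b_ua_{y'}$, and hence the chain $\cdots y\;v\mid u\;y'\cdots$.

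\paragraph{The script of a reaction.}
Consider a reaction with first reactant $P$, second reactant $Q$, and first product $P'$.
For a rearrangement, let $Q'$ be the second product.
We start with the bare chain of $P$ on the left and that of $Q$ on the right, joined by the head $a_{t_P}a_{t_Q}$.
Unless stated otherwise, every pass below uses a script symbol that is created for this pass alone.
\begin{enumerate}
\item Move the head to the left end.
\item Perform one or more \emph{rounds}.
In a round the head moves to the right end and then back to the left end.
On the way back, a round may transpose one pair of adjacent agents $U,U^*$, neither of which is one of the two roots, as follows.
Directly after the right one of them, $U^*$, has been passed, perform an exchange, pass $U$ once from the right stack to the left stack, and then resume moving left:
\begin{equation}\label{eq:exchange}
y\;u\mid v\;y'
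\;\to\; y\;v\mid u\;y'
\;\to\; y\;v\;u'\mid y'
\;\to\; y\;v\mid u''\;y'
\;\to\; y\mid v'\;u''\;y'.
\end{equation}
Here $u,u',u''$ belong to $U$, and $v,v'$ belong to $U^*$.
For a rearrangement, use enough rounds to put the agents in the order of $P'$ followed by the reverse of $Q'$.
For an absorption, use one round without a transposition.
\item Move the head to the right end, using the block symbols of $P'$ when passing agents of $P'$.
For a rearrangement, then move the head left across the non-root agents of $Q'$, using the block symbols of $Q'$.
For an absorption of $(X)$, finish by opening $t_{P'}$ at $a_{r_X}$ and closing $r_X$.
\end{enumerate}
Each opening, closing, and exchange is one \emph{step}.
The \emph{script} is the resulting sequence of chains $K_0,\dots,K_\ell$, where $\ell\ge2$.
For a rearrangement, $K_\ell$ consists of the bare chains of $P'$ and $Q'$ joined by $a_{t_{P'}}a_{t_{Q'}}$.
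For an absorption, it is the bare chain of $P'$.

For $0<j<\ell$, the chain $K_j$ has exactly one edge between two $a$-vertices, which is a head or a chord.
We call it a \emph{script edge}.
A link $b_sa_{s'}$ that occurs in a bare chain or in a script is a \emph{support edge}, and then $s'$ is a \emph{support} of $s$.
In any chain or tour that uses this support edge, we again say that $s$ rests on $s'$.

The vertex $a_s$ is \emph{free} if $s$ is a top symbol.
The vertex $b_s$ is \emph{free} if $s$ is a root symbol or a display symbol.
All other vertices are \emph{bound}.
A \emph{free link} is a link with two free ends.
Finally, the \emph{tied pairs} are the pairs $(P_i,P_{i+1})$ with $1\le i<m$ for the blocks $P=(X_0,\dots,X_m)$, and the pairs $(v,u')$ and $(u'',v')$ for each occurrence of~\eqref{eq:exchange}.
Let $N$ be the total number of symbols.

\begin{lemma}\label{lem:scripts}
\begin{enumerate}[(a)]
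\item No script edge is a cap chord or a free link.
A script edge occurs in only one script, and in only one chain of it, except that an exchange does not change the script edge.
\item Root and display symbols have no support.
For $i\ge1$, the only support of $P_i$ is $P_{i-1}$.
The symbols $u$ and $v$ in~\eqref{eq:exchange} both have the two supports $y$ and $y'$.
Every other script symbol has exactly one support.
\item There is a bijection $\rho$ from the symbols to $\{1,\dots,N\}$, the \emph{rank}, such that the root symbols have the smallest ranks and every symbol has a larger rank than its supports.
\item If $(s,\hat s)$ is a tied pair, then $s$ is a support of $\hat s$, both $a_s$ and $b_s$ are bound, and every link at $a_s$ that is a support edge or a script edge leads to the gadget of $\hat s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The reactants and products of a reaction have only root symbols in common.
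So every opening introduces a symbol $s'$ that was not present earlier in the script.
The chord that it creates and the head after the subsequent closing are both incident to $a_{s'}$.
Hence they are new in this script.

After phase~2, all agents between the two roots carry script symbols.
It follows that every script edge is incident to $a_s$ for a script symbol $s$, with at most two exceptions in each absorption.
If the product is $P'=(X_0,\dots,X_m)$, these are the chord between $P'_m$ and $r_{X_m}$ and, for $m\ge2$, the head between $P'_{m-1}$ and $r_{X_m}$.
Both determine $P'$ and hence the absorption, and the head has a bound end.
No script edge involves a display symbol.

(b) A symbol gets a support when it is opened, and it keeps that support unless it takes part in an exchange.
Phase~3 builds the bare chains of the products from their roots upwards.

(c) List first the root symbols, then the display symbols, and then the symbols $P_i$ with $i\ge1$ by increasing $i$.
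Then list the script symbols of each script in the reverse of the order in which they are closed.
When a script symbol is closed, all its supports are still present; for $u$ and $v$ this is visible in~\eqref{eq:exchange}.
So they come earlier in the list.

(d) Only the last assertion needs an argument.
Let $P=(X_0,\dots,X_m)$ and $1\le i<m$.
The symbol $P_i$ is uppermost in a stack only directly after $X_{i+1}$ has been passed off it, when $P$ is a reactant, or directly before $X_{i+1}$ is passed onto it, when $P$ is a product.
In both cases the head leads to $X_{i+1}$, and only $P_{i+1}$ ever rests on $P_i$.

The symbol $v$ is opened directly before~\eqref{eq:exchange} and closed in its last pass.
In between, $a_v$ is linked only to $U$.
In~\eqref{eq:exchange}, the vertex $a_{u''}$ is linked only to $U^*$.
The symbol $v'$ then rests on $u''$ until the head next moves to the right, at which time $U^*$ and $U$ are passed in direct succession.
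\end{proof}

\subsection{Assigning weights}\label{sec:weights}

Let $G$ be the graph on $V$ formed by the fixed edges, default edges, cap chords, support edges, script edges, and free links.
All other pairs of vertices are \emph{non-edges}.
We first define a weight function $c_0$, which governs the tidy tours.

\paragraph{Weights of the edges of $G$.}
Let $L$ be the largest number of steps in a script, and let $\Lambda:=30|\X|L$.
\begin{itemize}
\item Fixed edges and default edges have weight $0$. Cap chords have weight $-1$.
\item For each reaction with first reactant $P$ and second reactant $Q$, we call three free links \emph{docking links} and set
\[
c_0(b_{d_P}b_{d_Q}):=-2,\qquad c_0(a_{t_P}b_{d_Q}):=-4,\qquad c_0(a_{t_P}a_{t_Q}):=-6.
\]
A free link $b_{r_X}b_{d_P}$, for any $X$ and $P$, has weight $0$.
All remaining free links have weight $1$.
\item For each non-singleton block $P$, the support edge $b_{P_1}a_{P_0}$ has weight $-\Lambda w(P)$.
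For each occurrence of~\eqref{eq:exchange}, the support edge $b_ua_{y'}$ has weight $-1$.
All remaining support edges have weight $0$.
\item The script edges are weighted so that $c_0(K_j)=c_0(K_0)-j$ for $0<j<\ell$ in every script.
\end{itemize}
The last item is well defined by Lemma~\ref{lem:scripts}(a), because an exchange lowers the weight by exactly $1$.
The bare chain of a block $P$ has weight $-\Lambda w(P)$.
Since every reaction increases the total block weight, a script with reactants $P$ and $Q$ satisfies
\[
c_0(K_0)=-\Lambda\bigl(w(P)+w(Q)\bigr)-6
\quad\text{and}\quad
c_0(K_\ell)\le-\Lambda\bigl(w(P)+w(Q)+1\bigr)+1 .
\]
As $\Lambda\ge \ell+8$, we get the following.

\begin{observation}\label{obs:steps}
Every step of a script lowers $c_0$ by at least $1$, and the last step lowers it by at least $2$.
\end{observation}

\paragraph{Weights of the non-edges.}
Let $\Gamma:=1+\sum_{e\in E(G)}|c_0(e)|$.
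For each symbol $s$ put
\[
\alpha_s:=100^{\rho(s)}\,\Gamma,\qquad \beta_s:=100^{2N+1-\rho(s)}\,\Gamma .
\]
Then $\alpha_s\ge100\Gamma$ and $\beta_s\ge100\alpha_{s'}$ for all symbols $s,s'$.
If $\rho(s')<\rho(s)$, then $\alpha_s\ge100\alpha_{s'}$ and $\beta_{s'}\ge100\beta_s$.
The \emph{penalty} of a free vertex $x$ is $p(x):=0$.
Bound vertices have penalties $p(a_s):=\alpha_s$ and $p(b_s):=\beta_s$.
\begin{itemize}
\item For each tied pair $(s,\hat s)$, the non-edge $b_sb_{\hat s}$ is a \emph{probe link} and has weight $\beta_s/2+\beta_{\hat s}$.
\item Every other link $xz$ that is a non-edge has weight $p(x)+p(z)$.
\item A chord $a_sa_{s'}$ that is a non-edge has weight $\alpha_s/2$, where $\rho(s)>\rho(s')$.
\item All remaining non-edges lie within a gadget and have $c_0$-weight $0$.
\end{itemize}
We will often use that
\begin{equation}\label{eq:bounds}
c_0(e)\ge-\Gamma\ \text{ for every edge } e,
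\qquad
c_0(xz)\le p(x)+p(z)+\Gamma\ \text{ for every link } xz .
\end{equation}

\begin{observation}\label{obs:free}
Let $x$ and $x'$ be free vertices of one gadget, and let $xz$ be a link that is either a non-edge or a free link other than a docking link.
Then $c_0(x'z)\le c_0(xz)+1$.
If $x$ is an $a$-vertex, then $c_0(x'z)\le c_0(xz)$.
\end{observation}

Indeed, if $z$ is bound, then $c_0(x'z)\le p(z)=c_0(xz)$.
If $z$ is free, then $c_0(x'z)\le1$ and $c_0(xz)\in\{0,1\}$, where the value $0$ requires $x$ to be a $b$-vertex.

\paragraph{The final weights.}
Four more functions enforce tidiness.
Each is zero unless stated otherwise.
\begin{itemize}
\item $c_4(e):=1$ if $e$ is not a fixed edge.
\item $c_3(e):=1$ if $e$ is a link.
\item $c_2(e):=1$ if $e$ joins two $b$-vertices of the same gadget.
\item $c_1(b_sa_{s'}):=q+\bigl((s-s')\bmod q\bigr)$ if $b_sa_{s'}$ is a jump in a gadget with $q$ symbols. This value lies in $[q,2q)$.
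\end{itemize}
Let $\Omega:=1+2|V|\max_{i,e}|c_i(e)|$.
The TSP instance is the complete graph on $V$ with the weights $c:=\sum_{i=0}^4\Omega^i c_i$.
By the choice of $\Omega$, tours are compared lexicographically by their values under $(c_4,c_3,c_2,c_1,c_0)$.

For fixed $k$, blocks and scripts have bounded length, and there are linearly many of them in the number of variables and constraints.
All weights have polynomially many bits.
So the instance can be constructed in polynomial time.

\section{Tidy tours}\label{sec:tidy}

\begin{lemma}\label{lem:tidy}
Every 2-optimal tour is tidy.
All tidy tours have the same values under $c_1,\dots,c_4$, and each of them is lighter than every tour that is not tidy.
\end{lemma}

\begin{proof}
Let $\tau$ be 2-optimal, and fix an orientation.
We establish four properties in turn.

\emph{(i) The tour contains all fixed edges.}
Suppose that the fixed edge $xz$ is missing.
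Then $xx^+$ and $zz^+$ are vertex-disjoint, and neither is fixed, since every vertex lies on only one fixed edge.
Recombining them lowers $c_4$.

All 2-swaps below keep the fixed edges.

\emph{(ii) The tour traverses every gadget in one piece.}
Otherwise it leaves some gadget by two links $xx^+$ and $zz^+$.
Recombining them creates the edge $xz$ inside the gadget and lowers $c_3$.

Now consider one gadget, with $q$ symbols.
Each of its vertices lies on exactly one non-fixed edge of $\tau$.

\emph{(iii) No edge of $\tau$ joins two $b$-vertices of the gadget.}
Suppose that $e$ is such an edge.
The gadget has as many $a$-vertices as $b$-vertices.
So one of its $a$-vertices lies on a non-fixed tour edge $e'$ that contains no $b$-vertex of the gadget.
Recombining $e$ and $e'$ keeps the number of links and lowers $c_2$.

Write $e_i$ for the fixed edge $a_ib_{i+1}$, directed from $a_i$ to $b_{i+1}$.
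By (i)--(iii), the path through the gadget is the reverse of a sequence $A$ of these directed edges, followed by another such sequence $B$.
One of the two sequences may be empty.
If $e_j$ directly follows $e_i$ in $A$ or in $B$, then the edge between them is a default edge when $j=i+1$.
Otherwise it is a jump of $c_1$-weight $q+((i+1-j)\bmod q)$.

Split the sequences as $A=A'A''$ and $B=B'B''$, where $A'B'$ is nonempty.
Reversing the subpath formed by $A'$ and $B'$ is a 2-swap, and it replaces the two sequences by $B'A''$ and $A'B''$.
It preserves (i)--(iii).

\emph{(iv) The tour contains no jump of the gadget.}
Suppose first that one sequence, say $B$, is empty.
If $A$ has a jump, then splitting $A$ there removes this jump and creates no other, which lowers $c_1$.

So let both sequences be nonempty.
Suppose that $e_i\in A$ and $e_{i+1}\in B$.
Split $A$ after $e_i$ and $B$ before $e_{i+1}$.
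The swap removes one jump if $A''$ is nonempty, and one jump if $B'$ is nonempty.
It creates at most one jump, and only if both are nonempty.
As the weights of jumps lie in $[q,2q)$, the swap lowers $c_1$ unless $e_i$ is last in $A$ and $e_{i+1}$ is first in $B$.
The same holds with the roles of $A$ and $B$ interchanged.
Hence the index sets of $A$ and $B$ are complementary cyclic intervals, and each sequence begins with the first and ends with the last element of its interval.

After a cyclic shift of the indices, $A$ consists of $e_1,\dots,e_m$ with $m<q$ and begins with $e_1$, while $B$ ends with $e_q$.
If $A$ has a jump, then its first jump leads from some $e_i$ to some $e_j$ with $i+2\le j\le m$.
Split $A$ before $e_j$, and take $B'=B$.
The swap replaces this jump, of weight $2q+i+1-j$, by the jump from $e_q$ to $e_j$, of weight $2q+1-j$.
This lowers $c_1$.
By symmetry, $B$ has no jump either, which proves (iv).

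In any tour with properties (i)--(iv), the sequences $A$ and $B$ run through cyclic intervals in order.
If one of them is empty, the gadget is in a pure state.
Otherwise it is in a mixed state.
Thus (i)--(iv) characterize the tidy tours.
Finally, every tour satisfies $c_4\ge|V|/2$, $c_3\ge|\X|$, $c_2\ge0$, and $c_1\ge0$, with equality throughout exactly if (i)--(iv) hold.
This proves the second sentence of the lemma.
\end{proof}

From now on all swaps are between tidy tours, so their gains are given by $c_0$.

\section{No local optimum with non-edges}\label{sec:nonedges}

This section determines the structure of all 2-optimal tours.
The probe links have the following purpose.
Suppose that $\hat s$ rests on $s$, but $s$ has lost its own support.
Reversing the gadget of $s$ then creates a probe link and is improving.
It exposes the hand $a_s$, at which the root symbol can be opened, and so the damaged block begins to fall apart.

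\begin{lemma}\label{lem:optimum}
Every 2-optimal tour consists of the capped chains of the blocks of a stable partition, joined by free links.
In particular, it contains no non-edge.
\end{lemma}

\begin{proof}
Let $\tau$ be 2-optimal.
By Lemma~\ref{lem:tidy}, it is tidy.
We prove a series of claims, in each case by exhibiting an improving 2-swap if the claim fails.

\begin{claim}\label{cl:a}
If a hand $a_s$ is bound, then its link is an edge of $G$.
\end{claim}
\begin{claimproof}
Otherwise its link $a_sz$ has weight $\alpha_s+p(z)$.
Let $r$ be the root symbol of the agent.
Then $r\ne s$, because $a_r$ is free, and so $\rho(r)<\rho(s)$.
Open $r$ at $a_s$.
The new chord has weight at most $\alpha_s/2$, and the new link $b_rz$ has weight at most $p(z)+\Gamma$.
The gain is at least $\alpha_s/2-\Gamma>0$.
\end{claimproof}

\begin{claim}\label{cl:mixed}
The tour contains no probe link.
If a hand $b_s$ of a mixed state is bound, then its link is a support edge.
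\end{claim}
\begin{claimproof}
Suppose that a gadget is in the mixed state $\{s,s'\}$ and that its link $b_sz$ has weight at least $\beta_s/2+p(z)$.
By~\eqref{eq:bounds}, closing $s$ gains at least
\[
\bigl(\beta_s/2+p(z)-\Gamma\bigr)-\bigl(\alpha_{s'}+p(z)+\Gamma\bigr)>0 .
\]
So this situation does not occur.

Now suppose that $\tau$ contains the probe link $b_sb_{\hat s}$ of a tied pair $(s,\hat s)$.
By the preceding paragraph, the gadget of $s$ is in a pure state.
By Claim~\ref{cl:a} and Lemma~\ref{lem:scripts}(d), the link at $a_s$ also leads to the gadget of $\hat s$.
Then these two gadgets form a cycle, which contradicts $|\X|\ge3$.

Hence a link $b_sz$ of $\tau$ at a bound hand $b_s$ is either a support edge or a non-edge of weight $\beta_s+p(z)$.
For a mixed state, the first paragraph excludes the latter.
\end{claimproof}

\begin{claim}\label{cl:tied}
If $(s,\hat s)$ is a tied pair and $\hat s$ rests on $s$, then the link at $b_s$ is a support edge.
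\end{claim}
\begin{claimproof}
The gadget of $s$ is in a pure state, since $a_s$ is a hand.
Suppose that its link $b_sz$ is not a support edge.
By Claim~\ref{cl:mixed}, it has weight $\beta_s+p(z)$.
Recombining the two links of this gadget replaces $b_{\hat s}a_s$ and $b_sz$ by $b_{\hat s}b_s$ and $a_sz$.
The gain is at least
\[
\bigl(\beta_s+p(z)-\Gamma\bigr)-\bigl(\beta_s/2+\beta_{\hat s}\bigr)-\bigl(\alpha_s+p(z)+\Gamma\bigr).
\]
This is positive, because $\beta_{\hat s}$, $\alpha_s$, and $\Gamma$ are all at most $\beta_s/100$.
\end{claimproof}

\begin{claim}\label{cl:chord}
Every chord in $\tau$ is an edge of $G$.
\end{claim}
\begin{claimproof}
Suppose that $\tau$ contains a chord $a_sa_{s'}$ that is a non-edge, where $\rho(s)>\rho(s')$.
Let $b_sz$ be the link at $b_s$.
If $b_s$ is free, then $c_0(b_sz)\ge p(z)-\Gamma$.
If $b_s$ is bound, then by Claim~\ref{cl:mixed} the vertex $z$ is the $a$-vertex of a support of $s$, so $p(z)\le\alpha_s/100$.
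In both cases $c_0(b_sz)\ge p(z)-\alpha_s/100-\Gamma$.
Closing $s$ therefore gains at least
\[
\alpha_s/2+\bigl(p(z)-\alpha_s/100-\Gamma\bigr)-\bigl(\alpha_{s'}+p(z)+\Gamma\bigr)>0 .\qedhere
\]
\end{claimproof}

\begin{claim}\label{cl:script}
The tour contains no script edge and no docking link.
\end{claim}
\begin{claimproof}
Suppose first that $\tau$ contains the head of a chain $K_j$ of some script, where $0\le j<\ell$.
This includes the docking links $a_{t_P}a_{t_Q}$.
Both gadgets at the head are in pure states.
So the next opening of the script can be performed in $\tau$.
It removes and adds the same edges as in the script, and it is improving by Observation~\ref{obs:steps}.

Next suppose that $\tau$ contains a chord $a_sa_{s'}$ of a script, where $s$ is the symbol that the script closes next.
We distinguish four cases.

\emph{Case 1: $s$ is a root symbol.}
Then the closing is the last step of an absorption, and the chord has weight $c_0(K_{\ell-1})-c_0(K_\ell)\ge2$.
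Both $b_s$ and $a_{s'}$ are free.
The link at $b_s$ is a non-edge or a free link, and it is not a docking link.
By Observation~\ref{obs:free}, closing $s$ gains at least $1$.

In the other cases $b_s$ and $b_{s'}$ are bound, so both $s$ and $s'$ rest on supports by Claim~\ref{cl:mixed}.
If $s$ rests on the same symbol as it does when the script closes it, then closing $s$ removes and adds the same edges as in the script and is improving.

\emph{Case 2: $s$ has only one support.}
Then we are done by this remark.

\emph{Case 3: $s=v$ and $s'=v'$ in~\eqref{eq:exchange}.}
Then $v'$ rests on its only support $u''$.
By Claim~\ref{cl:tied}, $u''$ rests on its only support $y'$.
So the hand $a_{y'}$ is taken, and $v$ rests on $y$, as in the script.

\emph{Case 4: $s=u$ and $s'=u'$ in~\eqref{eq:exchange}.}
If $u$ rests on $y'$, then this is as in the script.
So let $u$ rest on $y$.
The symbol $u'$ rests on its only support $v$.
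By Claim~\ref{cl:tied}, $v$ rests on a support, which must be $y'$.
Thus the two adjacent gadgets of $u$ and $v$ lie between the links $a_yb_u$ and $b_va_{y'}$.
Recombining these links gives $a_yb_v$ and $b_ua_{y'}$, and the gain is $1$.

By Lemma~\ref{lem:scripts}(b), there are no other cases.

It remains to exclude the docking links $a_{t_P}b_{d_Q}$ and $b_{d_P}b_{d_Q}$.
For a display symbol $d$, the vertex $a_d$ is bound, and its only edge of $G$ besides its fixed and default edges is its cap chord.
By Claims~\ref{cl:a} and~\ref{cl:chord}, if $d$ is present, then $\tau$ contains that cap chord.
Hence, if $\tau$ contains $a_{t_P}b_{d_Q}$, then closing $d_Q$ gains $(-4-1)-(-6)=1$.
If $\tau$ contains $b_{d_P}b_{d_Q}$, then closing $d_P$ gains $(-2-1)-(-4)=1$.
\end{claimproof}

By Claims~\ref{cl:chord} and~\ref{cl:script}, every mixed state in $\tau$ has the form $\{t_P,d_P\}$.

\begin{claim}\label{cl:covered}
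If a gadget is in the pure state $s$, then some symbol rests on $s$.
No script symbol is present.
\end{claim}
\begin{claimproof}
If $a_s$ is bound, then its link is a support edge by Claims~\ref{cl:a} and~\ref{cl:script}.
Otherwise $s=t_P$ for a block $P$.
If the link at $a_s$ is not a support edge, then by Claim~\ref{cl:script} it is a non-edge or a free link other than a docking link.
By Observation~\ref{obs:free}, opening $d_P$ at $a_s$ does not increase the weight of the link, and it adds a cap chord of weight $-1$.
This swap is improving.

Now suppose that script symbols are present, and let $s$ be the one of largest rank.
Its gadget is in a pure state, so a symbol of larger rank rests on it.
By Lemma~\ref{lem:scripts}(b), that symbol is a script symbol as well, a contradiction.
\end{claimproof}

Let $P=(X_0,\dots,X_m)$ be a block, and suppose that $P_i$ is present for some $i\ge1$.
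We show that $P_i$ rests on $P_{i-1}$.
If $i=m$, then only script symbols could rest on $P_i$.
So its gadget is in a mixed state by Claim~\ref{cl:covered}, and Claim~\ref{cl:mixed} applies.
If $i<m$, then its gadget is in a pure state.
By Claim~\ref{cl:covered}, $P_{i+1}$ rests on $P_i$, and Claim~\ref{cl:tied} applies.

It follows that for every mixed state $\{t_P,d_P\}$ the tour contains the whole capped chain of $P$.
Every pure state lies in exactly one of these chains, as we see by repeatedly moving to the symbol that rests on it, which increases the rank.
So $\tau$ consists of the capped chains of the blocks of a partition $\pi$, joined by free links.
None of these is a docking link.

It remains to show that $\pi$ is stable.
There are as many root ends as display ends.
So if some link joins two display ends, then another joins two root ends, and recombining them gains $2$.
Hence every link between the chains joins a display end to a root end.
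We can thus orient $\tau$ so that it traverses every chain from its root end to its display end.
Suppose that $P,Q\in\pi$ are the reactants of a reaction.
Recombining the links that leave $b_{d_P}$ and $b_{d_Q}$ removes two links of weight $0$.
It adds the docking link $b_{d_P}b_{d_Q}$ of weight $-2$ and a link of weight $1$ between two root ends.
This swap is improving, a contradiction.
\end{proof}

\section{Standard tours}\label{sec:standard}

A tour is \emph{standard} if it is tidy and contains no non-edge.
The \emph{pieces} of a standard tour are the components that remain when its free links are deleted.

\begin{lemma}\label{lem:pieces}
Every piece is either the bare or capped chain of a block, or a chain with the same gadget states as a chain $K_j$ of a script, where $0<j<\ell$.
In the second case its $c_0$-weight differs from that of $K_j$ by at most $1$.
\end{lemma}

\begin{proof}
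In a standard tour, every bound $b$-hand lies on a support edge, and every free $b$-hand lies on a free link.
So from any $b$-hand we can descend along support edges, with decreasing rank, until we reach a free link.
Conversely, from a pure state we can ascend along support edges, with increasing rank, until we reach a mixed state, a script edge, or a free link.
Hence every piece arises in one of three ways:
by descending from a pure state whose $a$-hand lies on a free link, by descending from both sides of a cap chord, or by descending from both sides of a script edge.
By Lemma~\ref{lem:scripts}(b), the first two ways give the bare and the capped chain of a block.

In the third case, let $K_j$ be a chain of a script that contains the script edge.
The two descents agree with $K_j$ as long as the symbols they meet have only one support.
The exceptions are the symbols $u$ and $v$ of an exchange, and $K_j$ contains such symbols from at most one exchange.

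Suppose that only one of $u$ and $v$ is present in $K_j$.
In $K_j$ it rests on one of $y$ and $y'$.
The agent of the other lies on its opposite side, in the part of the piece that is already determined.
That agent has no unused $a$-hand, so the piece equals $K_j$.

If both $u$ and $v$ are present, then their gadgets are adjacent, and they rest on $y$ and $y'$ in one of the two possible ways.
The two resulting chains have the same gadget states, and their weights differ by $1$.
\end{proof}

We associate a partition $\pi(\tau)$ with each standard tour $\tau$.
A piece that is the chain of a block contributes this block.
A piece that belongs to the script of a reaction contributes the two reactants.
By Lemma~\ref{lem:scripts}(a), this is well defined.
Let $\R$ be the set of standard tours $\tau$ for which $\pi(\tau)$ is complete.
For $\tau\in\R$, put $g(\tau):=\sigma(\pi(\tau))$.

\begin{lemma}\label{lem:closed}
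If $\tau\in\R$ and $\tau'$ is any tour with $c(\tau')<c(\tau)$, then $\tau'\in\R$ and $f(g(\tau'))\ge f(g(\tau))$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tidy}, $\tau'$ is tidy, and $c_0(\tau')<c_0(\tau)<\Gamma$.
A non-edge in a tidy tour is a link or a chord and has weight at least $50\Gamma$, while the edges of $G$ contribute more than $-\Gamma$ in total.
So $\tau'$ is standard.

By Lemma~\ref{lem:pieces}, the weight of a piece differs by at most $L+6$ from $-\Lambda$ times the total weight of the blocks that it contributes.
A free link has weight at most $6$ in absolute value.
There are at most $|\X|$ pieces and equally many free links.
Hence
\[
\bigl|c_0(\tau)+\Lambda\,w(\pi(\tau))\bigr|\le|\X|(L+12)<\Lambda/2,
\]
and the same holds for $\tau'$.
Since block weights are integers, $w(\pi(\tau'))\ge w(\pi(\tau))$.
Now apply Lemma~\ref{lem:partition}(b).
\end{proof}

A $k$-swap may advance one script and move another one backwards at the same time.
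The private agents and the lock ensure that it still simulates at most one flip.

\begin{lemma}\label{lem:oneflip}
Suppose that $\tau'$ arises from $\tau\in\R$ by an improving $k$-swap.
Then $g(\tau')$ is equal to $g(\tau)$ or arises from it by an improving flip.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:closed}, $\tau'\in\R$.
As $\pi(\tau)$ and $\pi(\tau')$ are complete, no piece of either tour belongs to an absorption, and the root symbol of a private agent is present in neither tour.

Let $C^*$ be a constraint for which $\pi(\tau)$ and $\pi(\tau')$ record different sets.
The swap removes at most $k$ edges, so one of the $k+1$ private agents of $C^*$ has the same state in both tours.
Let $s$ be a symbol of this state that is not a display symbol.
If $s$ were a script symbol, then the pieces containing it in $\tau$ and $\tau'$ would contribute the same reactants, and the recorded sets would agree.
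So $s=P_i$ for some block $P$ and some $i\ge1$.

In each of the two tours, the piece containing $s$ is the chain of $P$ or belongs to a rearrangement that has $P$ as a reactant or product.
Only commits change recorded sets.
So the set recorded for $C^*$ in that tour is the one recorded by $P$, unless $P=M^2_\mu$ for a transfer $\mu$ and the piece belongs to the commit of $\mu$.
Since the two recorded sets differ, we must have $P=M^2_\mu$.
In the notation of Section~\ref{sec:blocks}, either $C^*=C$ and the two sets are $S$ and $S+\xi$, or $C^*=D$ and they are $T$ and $T-\xi$.

Every piece in which a non-root symbol of a block $M^2_\mu$ is present contains the agent $X_Z^1$.
Moreover, a piece contains such symbols for at most one $\mu$.
Hence the transfer $\mu$ is the same for all constraints $C^*$ as above.

Thus, if $g(\tau)\ne g(\tau')$, then the two assignments differ exactly in $\xi$.
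In one of them $C$ and $D$ hold $S$ and $T$, and in the other they hold $S+\xi$ and $T-\xi$.
By the definition of a transfer, the two objective values are different.
By Lemma~\ref{lem:closed}, that of $g(\tau')$ is the larger one.
\end{proof}

\section{PLS-completeness for \texorpdfstring{$k\ge2$}{k >= 2}}\label{sec:complete}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:DM}, it suffices to give a tight \pls-reduction from $(6,2,2)$-MCA to TSP/$k$-Opt.
Let $h(I)$ be the instance of Section~\ref{sec:reduction}, with a constant added to all weights that makes them positive and metric.
Let $\R$ and $g$ be as in Section~\ref{sec:standard}, and let $g$ map every tour outside $\R$ to the all-zero assignment.
Both $h$ and $g$ can be computed in polynomial time.

Let $\tau$ be $k$-optimal, and hence 2-optimal.
By Lemma~\ref{lem:optimum}, $\tau$ is standard and $\pi(\tau)$ is stable.
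By Lemma~\ref{lem:partition}(a), $\tau\in\R$ and $g(\tau)$ is a local optimum of $I$.
So $(h,g)$ is a \pls-reduction, and (T1) holds.

For (T2), let an assignment be given.
For each constraint $C$, list the variables that it holds in a sequence $S_C$.
Join the capped chains of the blocks $[C,S_C]$ by free links in any order.
The resulting tour lies in $\R$, and $g$ maps it to the given assignment.

By Lemma~\ref{lem:closed}, no arc of the transition graph leaves $\R$.
So a path as in (T3) has at most one arc, and (T3) follows from Lemma~\ref{lem:oneflip}.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} determines the complexity of TSP/$k$-Opt for general and metric instances and every fixed $k\ge2$.
In particular, a 2-optimal tour can be found in polynomial time only if every problem in \pls{} can be solved in polynomial time.
Our proof does not address the following two questions.
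\begin{itemize}
\item Is TSP/2-Opt \pls-complete for points in the Euclidean plane?
Our reduction chooses the weights of many edges independently, which the geometry of the plane does not allow.
\item Can the number of different edge weights at each vertex be bounded by a constant?
Our treatment of non-edges uses a number of weight levels that grows with the instance.
\end{itemize}

\end{document}
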